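# The Iwatsuka conjecture fails, but by at most one eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured since 1987 that the magnetic Laplacian on $\mathbb R^2$ has purely absolutely continuous spectrum whenever the magnetic field depends on one variable and is not constant. We disprove this conjecture and determine how it fails. The field is only assumed to be locally integrable, with a primitive that tends to infinity in modulus. We prove that a nonconstant field produces at most one eigenvalue, and none unless the field is real analytic. Among fields that keep one sign on some half-line we find all the exceptions. For a given mean field, those with flat $n$-th band form a $2n$-parameter family, given by a forced Toda chain. It follows that the conjecture is true for every field that has a limit at one end. For fields that change sign, even the lowest band can be flat.

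## 1. Introduction

### 1.1. The problem

Let $B\in L^1_{\rm loc}(\mathbb R)$ be real and put $a(x)=\int_0^xB(t)\,dt$. Fields that agree almost everywhere are identified. The Iwatsuka Hamiltonian is the operator
$$H=-\partial_x^2+(-i\partial_y-a(x))^2\quad\text{in }L^2(\mathbb R^2),$$
defined by its quadratic form. We assume throughout that
$$|a(x)|\to\infty\quad\text{as }|x|\to\infty. \tag{1.1}$$
This includes the classical setting $0<B_-\le B\le B_+$.

The Fourier transform in $y$ turns $H$ into the direct integral of the operators
$$h(k)=-\frac{d^2}{dx^2}+(k-a(x))^2,\qquad k\in\mathbb R .$$
They form an analytic family of type (B) with compact resolvent [Ka, Ch. VII]. Their eigenvalues $0<E_0(k)<E_1(k)<\cdots$, the *band functions*, are simple and real analytic. Thus $H$ is unitarily equivalent to the direct sum of the operators of multiplication by $E_n$ in $L^2(\mathbb R)$. Each summand is purely absolutely continuous unless $E_n$ is constant, in which case the band is called *flat*. So $H$ has no singular continuous spectrum. Its eigenvalues are the values of the flat bands, and they have infinite multiplicity.

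For constant $B$ all bands are flat. The following conjecture, usually named after Iwatsuka, goes back to Cycon, Froese, Kirsch and Simon [CFKS, §6.5]; see also [EK2, §7.2.3] and [LWW, MiP].

> **Conjecture.** If $B$ is not constant, then $H$ has purely absolutely continuous spectrum.

If $a$ has the same sign at both ends, then $E_0(k)\ge\inf_x(k-a(x))^2$ is unbounded and no band is flat. Replacing $B$ by $-B$ only reflects $k$. So the case to study is
$$a(x)\to\pm\infty\quad\text{as }x\to\pm\infty. \tag{1.2}$$

### 1.2. Previous results

Iwatsuka [Iw] proved absolute continuity for smooth fields between two positive constants with $\limsup_{-\infty}B<\liminf_{+\infty}B$, and for certain local perturbations of a constant field. Further sufficient conditions are due to Măntoiu and Purice [MP], Exner and Kovařík [EK1], and Tušek [Tu]. Leschke, Warzel and Weichlein [LWW] treated random fields. Miranda [Mi] and Miranda and Popoff [MiP] studied perturbations of $H$ near the band edges, for fields that behave differently at the two ends.

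Most recently, Maichine [Ma] treated positive continuous fields $B=\beta+q$ in two cases: $q$ has compact support and one sign near an edge of its support, or $q$ vanishes at infinity and has exactly two nodal domains. He records that the conjecture is open for general $q$ vanishing at infinity, and that his results do not cover all compactly supported $q$.

Flat bands are known to occur for related operators that contain a potential. Novikov and Veselov [NV] used chains of Laplace transformations, which obey the Toda equations, to construct Pauli operators with two infinitely degenerate levels. Danilov [Da] constructed, for a constant magnetic field, nonconstant periodic electric potentials that preserve a prescribed excited Landau level.

### 1.3. Results

**A counterexample.** Fix $0<\varepsilon<\ln\frac32$ and solve
$$v''=6(1-e^{v}),\qquad v(0)=\varepsilon,\quad v'(0)=0 .$$
By conservation of energy, $v$ is periodic and nonconstant, with maximum $\varepsilon$. Hence $B=3-2e^v$ is analytic, periodic, nonconstant and strictly positive, and $a=x+v'/3$. Direct differentiation shows that, for every real $k$, the Schwartz function
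$$\psi_k(x)=\Big(k-x+\tfrac16v'(x)\Big)\exp\Big(-\tfrac12(x-k)^2-\tfrac13v(x)\Big)$$
satisfies $h(k)\psi_k=3\psi_k$. So $3$ is an eigenvalue of $H$, and the conjecture is false.

Our first theorem says that every flat band has eigenfunctions of this kind. Primes always denote derivatives in the space variable.

**Theorem 1.** *Assume (1.2). A real number $E$ is an eigenvalue of $H$ if and only if the equation*
$$P''+2(k-a)P'+(E-B)P=0 \tag{1.3}$$
*has a solution that is a monic polynomial in $k$,*
$$P(x,k)=k^N+p_1(x)k^{N-1}+\dots+p_N(x),\qquad p_j\in W^{2,1}_{\rm loc}(\mathbb R),\quad N\ge0 .$$
*In that case $B$ is real analytic.*

The second theorem shows that the conjecture is true up to a single band.

**Theorem 2.** *Assume (1.1). If $B$ is not constant, then at most one band is flat. Thus the spectrum of $H$ is purely absolutely continuous apart from at most one eigenvalue.*

The examples in [NV] show that the corresponding statement for the Pauli operator is false.

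We next list the exceptions. Let $n\ge1$, $\beta>0$ and $E=(2n+1)\beta$. Consider the real solutions of
$$u_j''=U_{j+1}-2U_j+U_{j-1},\qquad U_j=e^{u_j}\qquad(1\le j\le n), \tag{1.4}$$
with the end conditions
$$U_0=0,\qquad U_{n+1}=2E-U_n . \tag{1.5}$$
Let $\mathcal T_n(\beta)$ be the set of all fields $B=E-U_n$ obtained in this way. Let $\mathcal T_0(\beta)$ consist of the constant field $\beta$.

**Theorem 3.**

*(a) All solutions of (1.4)–(1.5) exist on $\mathbb R$, and distinct data $(u(0),u'(0))\in\mathbb R^{2n}$ give distinct fields. If $B\in\mathcal T_n(\beta)$, then $B$ and $a(x)-\beta x$ are bounded, and $E_n(k)\equiv(2n+1)\beta$.*

*(b) Every $B\in\mathcal T_n(\beta)$ other than the constant $\beta$ satisfies $\inf_x\operatorname{osc}_{[x,x+1]}B>0$. For $n\ge1$, the set $\mathcal T_n(\beta)$ contains nonconstant periodic fields arbitrarily close to $\beta$ in the uniform norm.*

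*(c) Conversely, assume (1.2) and let $B\ge0$ on some half-line. If $E_n$ is constant, then $B\in\mathcal T_n(\beta)$ for some $\beta>0$.*

For fields bounded below by a positive constant, this decides completely when $H$ is purely absolutely continuous. In the general setting we obtain the following criteria.

**Corollary 4.** *Assume (1.1) and let $B$ be nonconstant. Then $H$ is purely absolutely continuous in each of the following cases:*

1. *$B$ is not real analytic on $\mathbb R$;*
2. *$B$ extends to an entire function;*
3. *$B$ has a limit in $[-\infty,\infty]$ at $+\infty$ or at $-\infty$;*
4. *$B$ has one sign on some half-line, and either $B$ is unbounded or $a(x)-\beta x$ is unbounded for every $\beta\in\mathbb R$.*

Case 3 settles the problem of equal limits left open in [Ma].

The sign condition in Theorem 3(c) cannot be dropped.

**Theorem 5.** *There are real analytic periodic fields that change sign, have mean $\beta>0$, and satisfy $E_0(k)\equiv5\beta$.*

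Section 6 gives the analogous classification for a constant field with an electric potential $V(x)$.

We do not treat fields that violate (1.1), for which the fibres may have essential spectrum. For fields that change sign on every half-line, our description of the exceptions is the criterion of Theorem 1, not an explicit parametrization.

### 1.4. Method

As in Thomas's argument for periodic operators [Th], we make $k$ complex. For a flat band, the logarithmic derivative of the eigenfunction is then meromorphic in $k$. Decay at $x=-\infty$ controls it for $\operatorname{Re}k\ge0$, and decay at $x=+\infty$ controls it for $\operatorname{Re}k\le0$. It is therefore rational, which gives Theorem 1.

For Theorem 2 we make $x$ complex and blow up at a singularity of $B$. The necessary a priori bound is proved by Zalcman's rescaling method [Za].

The construction in Theorem 3(a) is the mechanism of [NV, Da] with a different end condition, written in terms of orthogonal polynomials as in Moser's treatment of the Toda chain [Mo].

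## 2. Proof of Theorem 1

Assume (1.2) and write $w=k-a(x)$. The substitution
$$\psi(x,k)=e^{\int_0^xw}\,P(x,k) \tag{2.1}$$
transforms (1.3) into the eigenvalue equation
$$\psi''=(w^2-E)\psi . \tag{2.2}$$

For a monic polynomial $P$ put $p_0=1$ and $p_j=0$ for $j>N$. Comparing powers of $k$, we see that (1.3) is equivalent to
$$2p_{j+1}'=-p_j''+2ap_j'+(a'-E)p_j\qquad(j\ge0). \tag{2.3}$$
Substituting the equation with $j=0$ into the others gives
$$a'=E+2p_1',\qquad p_j''=-2p_{j+1}'+2ap_j'+2p_1'p_j\quad(1\le j\le N). \tag{2.4}$$
This is a first-order system with polynomial right-hand side in the unknowns $(a,p_j,p_j')$. So if $P$ exists, then $a$ and all the $p_j$ are real analytic. It remains to prove the equivalence in Theorem 1.

### 2.1. A flat band gives a polynomial solution

Suppose $E$ is an eigenvalue of $h(k)$ for all real $k$. Let $\mathcal Q=\{f\in H^1(\mathbb R):af\in L^2\}$. For $k\in\mathbb C$, let $K(k)$ be the space of solutions of (2.2) that lie in $\mathcal Q$.

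**Lemma 2.1.** *The space $K(k)$ is one-dimensional for every $k\in\mathbb C$. For each $x$, the ratio $m(x,k)=\psi'(x)/\psi(x)$, where $0\ne\psi\in K(k)$, is a holomorphic map from the $k$-plane to the Riemann sphere.*

*Proof.* Regard
$$h(k)-E=(h(0)+1)-2ka+(k^2-E-1)$$
as an operator $\mathcal Q\to\mathcal Q^*$. The first term is an isomorphism. The others are compact, since they are bounded from $\mathcal Q$ to $L^2$ and the embedding $L^2\subset\mathcal Q^*$ is compact. So this is an entire family of Fredholm operators of index zero. It is not invertible for any real $k$, so by the analytic Fredholm theorem it is not invertible for any $k$. Hence $K(k)\neq0$. The Wronskian of two elements of $K(k)$ is constant and integrable, hence zero. Thus $\dim K(k)=1$.

Fix $k_0$. Choose a continuous linear functional $\lambda$ on $\mathcal Q$ that is nonzero on $K(k_0)$, and choose $\chi\in\mathcal Q^*$ outside the range of $h(k_0)-E$. The operator $M(k)=h(k)-E+\lambda(\cdot)\chi$ is invertible for $k$ near $k_0$. Every $\psi\in K(k)$ satisfies $\psi=\lambda(\psi)M(k)^{-1}\chi$. So $M(k)^{-1}\chi$ is a holomorphic generator of $K(k)$. Its value at $x$ is holomorphic in $k$, and by (2.2) so is its derivative at $x$. These two numbers never vanish together. ∎

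For $\psi\in K(k)$, both $\psi'\bar\psi$ and its derivative are integrable. Hence
$$(\psi'\bar\psi)(x)=\int_{-\infty}^x\big(|\psi'|^2+(w^2-E)|\psi|^2\big)=-\int_x^{\infty}\big(|\psi'|^2+(w^2-E)|\psi|^2\big). \tag{2.5}$$

**Lemma 2.2.** *For $0\ne\psi\in K(k)$ put $f=\psi'+w\psi$ and $g=\psi'-w\psi$. For every compact interval $I$,*
$$\sup_I|g/f|\to0\qquad\text{as }|k|\to\infty\text{ in }\mathbb C .$$

*Proof.* The substitution
$$a(x)\mapsto-a(-x),\qquad k\mapsto-k,\qquad\psi(x)\mapsto\psi(-x) \tag{2.6}$$
preserves (1.2) and (2.2), and replaces $(g/f)(x)$ by $(g/f)(-x)$. So we may assume $\operatorname{Re}k\ge0$.

Fix $L>0$. Let $x_1$ be the leftmost point at which $a$ takes a given negative value. If this value is large enough in modulus, then $x_1$ lies to the left of $I$ and
$$a(x)\le a(x_1)<0\quad(x\le x_1),\qquad -\int_{x_1}^xa\ge L\quad(x\in I).$$
Put $\kappa=w(x_1)$, so that $\operatorname{Re}\kappa>0$. For $x\le x_1$ we have $w=\kappa+t$ with $t=t(x)\ge0$. Therefore
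$$\operatorname{Re}\big[\bar\kappa(w^2-E)\big]=(|\kappa|^2+t^2-E)\operatorname{Re}\kappa+2t|\kappa|^2\ge0$$
once $|k|$ is large. By (2.5),
$$|f(x_1)|^2-|g(x_1)|^2=4\operatorname{Re}\big[\bar\kappa\,(\psi'\bar\psi)(x_1)\big]\ge0 .$$
We may thus normalize $\psi$ so that $f(x_1)=1$ and $|g(x_1)|\le1$.

Put $(F,G)=e^{-\int_{x_1}^xw}(f,g)$. From (2.2) and $\psi=(f-g)/(2w)$ we get
$$F'=-\frac{E+B}{2w}(F-G),\qquad G'=-2wG+\frac{B-E}{2w}(F-G). \tag{2.7}$$
On the fixed interval $[x_1,\max I]$, the field $B$ is integrable, $\operatorname{Re}w$ is bounded below uniformly in $k$, and $1/w=O(|k|^{-1})$. Variation of constants and Gronwall's inequality give, uniformly on this interval,
$$F=1+O(|k|^{-1}),\qquad G=g(x_1)e^{-2\int_{x_1}^xw}+O(|k|^{-1}).$$
Hence $\limsup_{|k|\to\infty}\sup_I|g/f|\le e^{-2L}$. Since $L$ is arbitrary, the lemma follows. ∎

Since $m=w(f+g)/(f-g)$, the two lemmas show that $m(0,k)$ is meromorphic in $\mathbb C$ and that $m(0,k)/k\to1$ at infinity. It is therefore rational. It is also real on the real axis. Write
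$$m(0,k)=k+\frac{R(k)}{A(k)},$$
where $A$ and $R$ are coprime real polynomials and $A$ is monic. Let $N=\deg A$.

Let $\psi(x,k)$ solve (2.2) with $\psi(0,k)=A(k)$ and $\psi'(0,k)=kA(k)+R(k)$. This solution is entire in $k$ and spans $K(k)$ for every $k$. Define $P$ by (2.1).

Put $F=e^{-\int_0^xw}f$. Then, as in (2.7),
$$P=\frac{F}{2w}\Big(1-\frac gf\Big),\qquad \frac{F'}F=-\frac{E+B}{2w}\Big(1-\frac gf\Big).$$
By Lemma 2.2, for fixed $x$ we have $F(x)/F(0)\to1$ as $|k|\to\infty$, and hence $P(x,k)/A(k)\to1$. Thus the entire function $P(x,\cdot)$ is a monic polynomial of degree $N$. Its coefficients are real. They lie in $W^{2,1}_{\rm loc}$, by interpolation at $N+1$ values of $k$. This proves the "only if" part of Theorem 1.

For Section 4 we record that $P(x,\cdot)$ and $P'(x,\cdot)$ have no common zero, because $\psi(\cdot,k)\not\equiv0$, and that
$$m(x,k)=k-a(x)+\frac{P'(x,k)}{P(x,k)} . \tag{2.8}$$

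### 2.2. A polynomial solution gives a flat band

**Lemma 2.3.** *Assume (1.2). If $P$ is a real monic polynomial solution of (1.3), then the function (2.1) lies in $L^2(\mathbb R)$ for every real $k$.*

*Proof.* Fix real numbers $k_0<k_1<\dots<k_{N+1}$. Put $\psi_i=\psi(\cdot,k_i)$ and $q_i=(k_i-a)^2-E$. For large $x$ we have $q_0\ge q_i\ge1$.

Suppose $\psi_0\notin L^2(0,\infty)$. Since $(\psi_0\psi_0')'\ge\psi_0^2$ for large $x$, we have $\psi_0\psi_0'>0$ at some large point $X$. On $[X,\infty)$,
$$\psi_i(x)=\psi_i(X)+\psi_i'(X)(x-X)+\int_X^x(x-t)q_i(t)\psi_i(t)\,dt .$$
For $i=0$ all terms of the iteration series of this equation have the same sign. Comparing the series term by term gives $0<|\psi_0|$ and $|\psi_i|\le C|\psi_0|$ on $[X,\infty)$.

Lagrange interpolation gives constants $c_i$ with $P(x,k_0)=\sum_{i\ge1}c_iP(x,k_i)$. Hence
$$\psi_0(x)=\sum_{i\ge1}c_ie^{-(k_i-k_0)x}\psi_i(x)=o(|\psi_0(x)|)\qquad(x\to+\infty),$$
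a contradiction. The end $-\infty$ follows by the reflection (2.6). ∎

Given a monic polynomial solution, we may replace its coefficients by their real parts. The function (2.1) is then nonzero for all but finitely many real $k$. It is an eigenfunction of $h(k)$, by Lemma 2.3 and because $h(k)$ is essentially self-adjoint on $C_c^\infty$. So some band function equals $E$ on an uncountable set, and is constant by analyticity. Theorem 1 is proved. ∎

## 3. Proof of Theorem 2

In this section $x$, $a$ and $E$ may be complex. A *solution* is a triple $(a,E,P)$ satisfying (1.3) with $B=a'$, where $a$ is holomorphic and $P$ is a monic polynomial in $k$ with holomorphic coefficients.

Solutions of degree $N$ are preserved by the transformations
$$\tilde a(z)=r\big(a(x_0+rz)-c\big),\qquad\tilde E=r^2E,\qquad\tilde P(z,k)=r^NP(x_0+rz,\,c+k/r), \tag{3.1}$$
where $x_0,c\in\mathbb C$ and $r\in\mathbb C\setminus\{0\}$. Also, if $a$ extends holomorphically to a larger disc, then so do all the $p_j$, by integration of (2.3).

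### 3.1. An a priori bound

**Lemma 3.1.** *For each $N$ there is a constant $C_N$ such that every solution of degree $N$ in a disc $|x-x_0|<\rho$ satisfies*
$$|B(x_0)|\le C_N(|E|+\rho^{-2}).$$
*In particular, if $B$ is entire, then it is constant.*

*Proof.* Suppose there is no such constant. After halving the radii, we have solutions near closed discs $|x-x_\nu|\le\rho_\nu$ with
$$|B_\nu(x_\nu)|\ge\nu^2\big(|E^{(\nu)}|+\rho_\nu^{-2}\big).$$
Let $y_\nu$ maximize $(\rho_\nu-|y-x_\nu|)^2|B_\nu(y)|$ on the disc. Put $d_\nu=\rho_\nu-|y_\nu-x_\nu|$ and $r_\nu=|B_\nu(y_\nu)|^{-1/2}$. Then
$$d_\nu/r_\nu\ge\nu,\qquad r_\nu^2|E^{(\nu)}|\le\nu^{-2},\qquad |B_\nu(y)|\le4r_\nu^{-2}\quad\text{for }|y-y_\nu|\le d_\nu/2 .$$

Apply (3.1) with $x_0=y_\nu$, $r=r_\nu$ and $c=a_\nu(y_\nu)$. The new fields are bounded by $4$ on $|z|\le\nu/2$ and have modulus $1$ at the origin. By the theorems of Montel and Liouville, a subsequence converges locally uniformly to a constant $\beta$ with $|\beta|=1$. The new primitives converge to $\beta z$, and the new energies converge to $0$.

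Multiply each new polynomial by a constant so that the coefficient vector of its Cauchy data at $z=0$ has norm one. Pass to a subsequence along which these data converge. By continuous dependence for linear equations, we obtain a nonzero solution of
$$\Pi''+2(k-\beta z)\Pi'-\beta\Pi=0$$
of the form $\Pi=\sum_{j=0}^M\pi_j(z)k^{M-j}$, with $M\le N$ and $\pi_0\not\equiv0$. Set $\pi_{M+1}=0$. Comparing coefficients gives $\pi_0'=0$ and
$$2\pi_{j+1}'=-\pi_j''+2\beta z\pi_j'+\beta\pi_j\qquad(0\le j\le M).$$
If $\pi_j$ is a polynomial of exact degree $j$, then so is the right-hand side, because $(2j+1)\beta\ne0$. By induction, $\pi_{M+1}$ has exact degree $M+1$. This is a contradiction.

If $B$ is entire, we let $\rho\to\infty$ and apply Liouville's theorem. ∎

### 3.2. Two flat bands are impossible

We may assume (1.2). Suppose $B$ is nonconstant and two bands are flat. Their values $E$ and $\hat E$ are distinct. Theorem 1 gives real analytic solutions $(a,E,P)$ and $(a,\hat E,Q)$, of degrees $N$ and $\hat N$, with coefficients $p_j$ and $q_j$.

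By (1.3), the polynomial
$$W=\frac{P'Q-PQ'}{\hat E-E}=\sum_{j=0}^{N+\hat N-1}\omega_jk^{N+\hat N-1-j}$$
satisfies $W'+2(k-a)W=PQ$. With all coefficients beyond the last set to zero, this reads
$$\omega_0=\tfrac12,\qquad 2\omega_{j+1}+\omega_j'-2a\omega_j=\sum_{i=0}^{j+1}p_iq_{j+1-i}\quad(j\ge0). \tag{3.2}$$
The energies do not appear in (3.2). This identity will therefore survive a blow-up in which both energies tend to zero.

**Step 1: growth near a singularity.** By Lemma 3.1, the Taylor series of $a$ at $0$ has a finite radius of convergence. There is a singular point on its circle of convergence. After a transformation (3.1), we may assume that all our functions are holomorphic in $D=\{|z-1|<1\}$ and that $a$ does not extend holomorphically across $z=0$.

Put $d(z)=1-|z-1|$. Let $\mathcal O_j$ be the class of holomorphic functions on $D$ that are $O(d^{-j})$. Cauchy's estimate shows that $f\in\mathcal O_j$ implies $f'\in\mathcal O_{j+1}$. For $j\ge1$ the converse holds, by integration along radii.

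Lemma 3.1 gives $a'\in\mathcal O_2$. Induction using (2.3), and then (3.2), yields
$$a\in\mathcal O_1,\qquad p_j,\ q_j,\ \omega_j\in\mathcal O_j .$$

**Step 2: blow-up limits.** Give $a$ the weight $1$, and give $p_j,q_j,\omega_j$ the weight $j$. For $r>0$, let $\delta_r$ act on a function of weight $j$ by $(\delta_rf)(z)=r^jf(rz)$. This preserves (3.2). It also preserves (2.3), with the energies multiplied by $r^2$.

As $r\downarrow0$, we have $d(rz)/r\to\operatorname{Re}z$ locally uniformly in the right half-plane. Let $\Omega$ be the set of locally uniform limits of the tuple $\delta_r(a,p_j,q_j,\omega_j)$ along sequences $r\downarrow0$. By Montel's theorem, $\Omega$ is nonempty and compact. It is invariant under every $\delta_r$.

From now on, $a,p_j,q_j,\omega_j$ denote the components of an element of $\Omega$. They satisfy (3.2), and both sequences $p_j$ and $q_j$ satisfy (2.3) with $E=0$. Each component $f$ of weight $j$ obeys
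$$|f(z)|\le C(\operatorname{Re}z)^{-j}. \tag{3.3}$$
In particular, the components of positive weight tend to zero as $z\to+\infty$. This fixes the constants of integration in (2.3), so
$$a=2p_1,\qquad p_j=q_j\quad\text{for all }j. \tag{3.4}$$

Define the *length* of an element of $\Omega$ as the largest $j$ with $p_j\not\equiv0$. We claim that no element has length $0$.

Otherwise $a=0$ and $p_j=0$ for all $j\ge1$. Along a sequence $r_\nu\downarrow0$, the rescaled solutions of (2.4) then have Cauchy data at $z=1$ tending to zero, and their parameters $r_\nu^2E$ also tend to zero. When $E=0$, the zero function solves (2.4) on all of $\mathbb C$. By continuous dependence on data and parameters, the rescaled solutions extend holomorphically to $|z-1|<2$ for large $\nu$. This continues the original $a$ across $0$, contrary to Step 1.

Let $\ell\ge1$ be the smallest length that occurs. Let $\Omega_\ell$ be the set of elements of length $\ell$. By minimality, it is defined by the closed conditions $p_j\equiv0$ for $j>\ell$. So $\Omega_\ell$ is compact and invariant under every $\delta_r$. For an element of $\Omega_\ell$ put
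$$\Phi(z,k)=\sum_{j=0}^\ell p_j(z)k^{\ell-j},\qquad \mathcal L=\partial_z^2+2(k-a)\partial_z-a' .$$
Then $\mathcal L\Phi=0$.

For each $z$, the polynomials $\Phi(z,\cdot)$ and $\Phi'(z,\cdot)$ are coprime. Indeed, a common root $k_0$ would give $\Phi(\cdot,k_0)\equiv0$, by uniqueness for the linear equation. Letting $z\to+\infty$ gives $k_0=0$. Then $p_\ell\equiv0$, which is false.

**Step 3: the integral of $a$ grows logarithmically.** Let $k_1,\dots,k_\ell$ be the roots of $\Phi(z,\cdot)$, and consider the resultant
$$\mathcal R(z)=\prod_{i=1}^\ell\Phi'(z,k_i).$$
It is a polynomial in the $p_j$ and $p_j'$, and it has no zeros. We claim that
$$\mathcal R'=(2\ell a+2p_1)\,\mathcal R . \tag{3.5}$$

The derivative of $\mathcal R$ along the system (2.4), with $N=\ell$, is a polynomial in $(a,p_j,p_j')$. So it suffices to check (3.5) at points of phase space where the roots are simple and $\mathcal R\ne0$. There $k_i'=-\Phi'/\partial_k\Phi$ and $\Phi''=-2(k_i-a)\Phi'$ at $k=k_i$. Hence
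$$\frac{\mathcal R'}{\mathcal R}=-2\sum_i(k_i-a)-\sum_i\frac{\partial_k\Phi'(z,k_i)}{\partial_k\Phi(z,k_i)} .$$
The last sum is the sum of the residues of $\partial_k\Phi'/\Phi=O(k^{-2})$, so it vanishes. Since $\sum_ik_i=-p_1$, this proves (3.5). By (3.4), we get $\mathcal R'=(2\ell+1)a\mathcal R$.

By compactness, $|\mathcal R(1)|$ lies between two positive constants on $\Omega_\ell$. Under $\delta_r$, the polynomial $\Phi$ becomes $r^\ell\Phi(rz,k/r)$, and $\mathcal R(1)$ becomes $r^{\ell(\ell+1)}\mathcal R(r)$. So $z^{\ell(\ell+1)}|\mathcal R(z)|$ lies between the same constants for all $z>0$. It follows that
$$\operatorname{Re}\int_1^za=-\gamma\ln z+O(1)\quad(0<z<\infty),\qquad\gamma=\frac{\ell(\ell+1)}{2\ell+1}\in(0,\ell). \tag{3.6}$$

**Step 4: the integral of $a$ is bounded.** Let $J$ be the largest index with $\omega_J\not\equiv0$. If $J\ge2\ell$, then (3.2) and (3.4) give $\omega_J'=2a\omega_J$. By (3.6), $|\omega_J(z)|$ is then comparable to $z^{-2\gamma}$. Since $2\gamma<J$, this contradicts (3.3) as $z\to+\infty$. So $J<2\ell$, and the polynomial
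$$\Psi=\sum_{j=0}^{2\ell-1}\omega_jk^{2\ell-1-j}$$
satisfies $\Psi'+2(k-a)\Psi=\Phi^2$.

Since $\Phi$ and $\Phi'$ are coprime, the map $(S,T)\mapsto T\Phi-S\Phi'$ is injective on pairs of polynomials in $k$ of degree less than $\ell$. By counting dimensions, it is a bijection onto the polynomials of degree less than $2\ell$. Hence there is a unique such pair with
$$\Psi=T\Phi-S\Phi' ,$$
and its coefficients are holomorphic in $z$. Substituting into the equation for $\Psi$ and using $\mathcal L\Phi=0$, we find
$$(T-S')\Phi'+\big(T'+2(k-a)T-a'S\big)\Phi=\Phi^2 .$$
So $\Phi$ divides $T-S'$, which has smaller degree. Therefore $T=S'$, and
$$\mathcal LS=\Phi . \tag{3.7}$$

Write $S=\sum_{j=1}^\ell s_jk^{\ell-j}$, with $s_2=0$ if $\ell=1$. The numbers $s_j(1)$ depend continuously on the element of $\Omega_\ell$, so they are bounded on $\Omega_\ell$. Under $\delta_r$, the polynomial $\Psi$ becomes $r^{2\ell-1}\Psi(rz,k/r)$. By uniqueness, $S$ becomes $r^{\ell-2}S(rz,k/r)$, so $s_j(1)$ becomes $r^{j-2}s_j(r)$. Hence
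$$|s_1(z)|\le Cz,\qquad|s_2(z)|\le C\qquad(z>0).$$

The coefficient of $k^\ell$ in (3.7) gives $2s_1'=1$, so $s_1=z/2$. The coefficient of $k^{\ell-1}$ then gives
$$2s_2'-a-\tfrac12za'=p_1=\tfrac12a,\qquad\text{that is,}\qquad a=\big(2s_2-\tfrac12za\big)' .$$
Both $s_2$ and $za$ are bounded on $(0,\infty)$. Hence $\int_1^za$ is bounded there. This contradicts (3.6) and proves Theorem 2. ∎

## 4. Proofs of Theorem 3 and Corollary 4

In parts (a) and (b) we may assume $n\ge1$, since $n=0$ is the Landau Hamiltonian.

### 4.1. The Toda flow

Put $v_j=U_j-2j\beta$. The end conditions (1.5) become $v_0=0$ and $v_{n+1}=-v_n$. So (1.4) reads
$$u''=-\mathsf Cv ,$$
where $\mathsf C$ is the $n\times n$ tridiagonal matrix with diagonal $(2,\dots,2,3)$ and off-diagonal entries $-1$. This matrix is positive definite. The system is Hamiltonian, with conserved energy
$$\mathcal E=\tfrac12\langle\mathsf C^{-1}u',u'\rangle+\sum_{j=1}^n\big(e^{u_j}-2j\beta u_j\big).$$
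The sublevel sets of $\mathcal E$ are compact, so all solutions are global and $u,u'$ are bounded. The unique minimum of $\mathcal E$ is the equilibrium $U_j=2j\beta$, $u'=0$, which gives $B=\beta$.

In particular $B$ is bounded. Moreover $B-\beta=-v_n=(\mathsf C^{-1}u'')_n$, so $a(x)-\beta x$ is bounded. Thus (1.2) holds, and the only possible constant value of $B$ is $\beta$.

The field determines $U_n$ and $U_{n+1}$, and then (1.4) determines $U_{n-1},\dots,U_1$ in turn. So distinct solutions give distinct fields.

### 4.2. The flat band

Put $a_n=a$ and $a_{j-1}=a_j-u_j'/2$ for $j=n,\dots,1$. By (1.5), $a_n'=(U_{n+1}-U_n)/2$. Then (1.4) gives
$$a_j'=\tfrac12(U_{j+1}-U_j)\quad(0\le j\le n),\qquad U_j'=2U_j(a_j-a_{j-1})\quad(1\le j\le n).$$
Define monic polynomials in $k$ by
$$P_{-1}=0,\qquad P_0=1,\qquad P_{j+1}=(k-a_j)P_j-\tfrac14U_jP_{j-1}. \tag{4.1}$$
We claim that
$$P_j'=-\tfrac12U_jP_{j-1}\qquad(0\le j\le n). \tag{4.2}$$

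This is clear for $j=0$ and $j=1$. If it holds for the index $j-1$, then
$$(U_jP_{j-1})'=2U_j(a_j-a_{j-1})P_{j-1}-\tfrac12U_jU_{j-1}P_{j-2}=2U_j\big[P_j-(k-a_j)P_{j-1}\big]. \tag{4.3}$$
If it also holds for $j$, then differentiating (4.1) and using (4.3) gives
$$P_{j+1}'=-\big(a_j'+\tfrac12U_j\big)P_j=-\tfrac12U_{j+1}P_j .$$
This proves (4.2).

Equations (4.2) and (4.3) with $j=n$ give
$$P_n''+2(k-a)P_n'+U_nP_n=0 .$$
Since $U_n=E-B$, this is (1.3). The computation is valid for any primitive $a$ of $B$. By Lemma 2.3, the function $\psi=e^{\int_0^xw}P_n$ lies in $L^2$ for every real $k$.

To identify the band, we count the zeros of $\psi$. By (4.1), $P_n(x,\cdot)$ is the characteristic polynomial of the Jacobi matrix with diagonal $a_0,\dots,a_{n-1}$ and off-diagonal entries $\frac12\sqrt{U_1},\dots,\frac12\sqrt{U_{n-1}}$. Its roots $k_1(x)<\dots<k_n(x)$ are real and simple, and they strictly interlace with those of $P_{n-1}$. Hence
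$$k_i'=\tfrac12U_n\frac{P_{n-1}(x,k_i)}{\partial_kP_n(x,k_i)}>0 .$$
The Jacobi matrix differs from $\beta x$ times the identity by a bounded matrix, so $k_i(x)-\beta x$ is bounded. Thus each $k_i$ is a bijection of $\mathbb R$, and $\psi(\cdot,k)$ has exactly $n$ zeros. By Sturm's oscillation theorem, $E_n(k)=E$ for every $k$. This proves (a).

### 4.3. Proof of (b)

Suppose that $\operatorname{osc}_{[x_\nu,x_\nu+1]}B\to0$ for some sequence $x_\nu$. A subsequence of the points $(u(x_\nu),u'(x_\nu))$ converges. The solution starting at the limit point has the same energy as $u$, and its field is constant on $[0,1]$. By analyticity that field is constant everywhere. By §4.1, the limit solution is the equilibrium. So $u$ has minimal energy, and $B=\beta$.

The linearization at the equilibrium is $\xi''=-\mathsf C\mathsf D\xi$, where $\mathsf D=\operatorname{diag}(2j\beta)$. The matrix $\mathsf{CD}$ is similar to the positive definite Jacobi matrix $\mathsf D^{1/2}\mathsf C\mathsf D^{1/2}$. So the frequencies are positive and distinct, and no other frequency is an integer multiple of the largest one. Under this nonresonance condition, Lyapunov's centre theorem [SM] gives a family of nonconstant periodic orbits that shrinks to the equilibrium. By §4.1 their fields are nonconstant. This proves (b).

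### 4.4. Proof of (c)

Since (1.2) holds and $B\ge0$ on a half-line, any point $x_0$ far enough out on that half-line satisfies
$$a(x)\le a(x_0)\quad(x\le x_0),\qquad a(x)\ge a(x_0)\quad(x\ge x_0).$$

Let $E_n\equiv E$, so that $E>0$. Let $P$, of degree $N$, be the polynomial constructed in §2.1. For $\operatorname{Im}k>0$ and $0\ne\psi\in K(k)$, the imaginary part of (2.5) is
$$\operatorname{Im}(\psi'\bar\psi)(x_0)=2\operatorname{Im}k\int_{-\infty}^{x_0}(\operatorname{Re}k-a)|\psi|^2=2\operatorname{Im}k\int_{x_0}^\infty(a-\operatorname{Re}k)|\psi|^2 .$$
The first integral is positive if $\operatorname{Re}k\ge a(x_0)$. The second is positive if $\operatorname{Re}k\le a(x_0)$. So the real rational function $m(x_0,\cdot)$ maps the upper half-plane into itself. Its poles are therefore real and simple, with negative residues.

If $N=0$, then $B=E$ by (2.4), and $n=0$. Let $N\ge1$. By (2.8) and the coprimality of $P$ and $P'$,
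$$-\frac{P'(x_0,k)}{P(x_0,k)}=\sum_{i=1}^N\frac{c_i}{k-k_i},\qquad c_i>0,$$
with distinct real $k_i$. The Stieltjes transform of a positive measure with $N$ atoms has a Jacobi continued fraction of length $N$ (see [Mo]). That is, there are real numbers $a_0,\dots,a_{N-1}$ and positive numbers $U_1,\dots,U_N$ such that
$$\sum_{i=1}^N\frac{c_i}{k-k_i}=\cfrac{U_N/2}{k-a_{N-1}-\cfrac{U_{N-1}/4}{k-a_{N-2}-\cdots-\cfrac{U_1/4}{k-a_0}}}=\frac{U_NP_{N-1}(k)}{2P_N(k)},$$
where the $P_j$ are defined from these numbers by (4.1). The two monic denominators have the same degree, so
$$P(x_0,\cdot)=P_N,\qquad P'(x_0,\cdot)=-\tfrac12U_NP_{N-1}. \tag{4.4}$$

Put $a_N=a(x_0)$ and $\beta=E/(2N+1)$. Solve (1.4)–(1.5), with $N$ in place of $n$, with the data
$$u_j(x_0)=\ln U_j,\qquad u_j'(x_0)=2(a_j-a_{j-1}).$$
Let $\tilde B\in\mathcal T_N(\beta)$ be the resulting field, and let $\tilde a$ be its primitive with $\tilde a(x_0)=a(x_0)$. Section 4.2 gives a monic polynomial solution $\tilde P$ of degree $N$ for $\tilde a$.

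By (4.2) and (4.4), the pairs $(a,P)$ and $(\tilde a,\tilde P)$ solve (2.4) with the same Cauchy data at $x_0$. Hence $B=\tilde B$. By (a) we have $E_N\equiv E$, so $N=n$. Theorem 3 is proved. ∎

### 4.5. Proof of Corollary 4

We may assume (1.2). Case 1 follows from Theorem 1. Case 2 follows from Theorem 1 and Lemma 3.1.

Under (1.2), $B$ cannot be nonpositive on a half-line. So case 4 follows from Theorem 3(a) and (c).

In case 3 the limit is nonnegative, again by (1.2). If it is $+\infty$, case 4 applies. If it is finite and positive, a flat band would contradict Theorem 3(b) and (c).

Finally, suppose the limit is $0$. For each $L>0$, the quantity $\sup_{[x_0,x_0+L]}|a-a(x_0)|$ tends to $0$ as $x_0$ goes to that end. Take $k=a(x_0)$ and use Dirichlet test functions on $[x_0,x_0+L]$. The min–max principle gives $\inf_kE_n(k)\le(n+1)^2\pi^2/L^2$. Hence $\inf_kE_n(k)=0$. Since $E_n(k)>0$, no band is flat. ∎

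## 5. Proof of Theorem 5

We look for a polynomial solution without real roots:
$$P=(k-\zeta)(k-\bar\zeta),\qquad\zeta(x)=\xi(x)+i\eta(x),\quad\eta>0 .$$
The left side of (1.3) is then a real polynomial in $k$ of degree at most two. It vanishes identically if its leading coefficient and its value at $k=\zeta$ vanish. These conditions are
$$B=E-4\xi',\qquad\zeta''=\frac{|\zeta'|^2}{i\eta}+2(a-\zeta)\zeta' .$$
Write $\zeta'=\sigma\eta e^{i\theta}$ and $a=\xi+b$. The conditions hold if $\xi'=\sigma\eta\cos\theta$ and
$$\eta'=\sigma\eta\sin\theta,\quad\theta'=-2\eta-\sigma\cos\theta,\quad\sigma'=2\sigma(b-\sigma\sin\theta),\quad b'=E-5\sigma\eta\cos\theta . \tag{5.1}$$

Put $\eta=\tau/\varepsilon$ and take $\theta$ as the independent variable. With $\Delta=2\tau+\varepsilon\sigma\cos\theta$, the system becomes
$$\frac{d\tau}{d\theta}=-\frac{\varepsilon\sigma\tau\sin\theta}{\Delta},\qquad\frac{d\sigma}{d\theta}=-\frac{2\varepsilon\sigma(b-\sigma\sin\theta)}{\Delta},\qquad\frac{db}{d\theta}=\frac{5\sigma\tau\cos\theta-\varepsilon E}{\Delta}.$$
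Take the data $\tau=\sigma=1$, $b=0$ at $\theta=0$. For $\varepsilon=0$ the solution is $\tau=\sigma=1$, $b=\frac52\sin\theta$. So for small $\varepsilon$ and bounded $E$, the solution exists on $[-\pi,\pi]$ and is analytic in $(\varepsilon,E)$.

By uniqueness, $\tau$ and $\sigma$ are even in $\theta$ and $b$ is odd. The solution is therefore $2\pi$-periodic as soon as $b(\pi)=0$.

Write $\sigma=1+\varepsilon\sigma_1+O(\varepsilon^2)$ and $b=\frac52\sin\theta+\varepsilon b_1+O(\varepsilon^2)$. The equations give
$$\sigma_1=\tfrac32(\cos\theta-1),\qquad\frac{db_1}{d\theta}=\tfrac52\sigma_1\cos\theta-\tfrac54\cos^2\theta-\tfrac12E .$$
Hence $b(\pi)/\varepsilon$ is analytic in $(\varepsilon,E)$, and
$$\frac{b(\pi)}{\varepsilon}=\frac\pi2\Big(\frac52-E\Big)+O(\varepsilon).$$
By the implicit function theorem, there is $E=E(\varepsilon)=\frac52+O(\varepsilon)$ for which $b(\pi)=0$.

Fix a small $\varepsilon>0$ and this value of $E$. Since $\theta'=-\Delta/\varepsilon$ is negative and bounded away from zero, we obtain a solution of (5.1) for which $\eta,\sigma,b,e^{i\theta}$ are periodic in $x$. Choose the constant of integration in $\xi$ so that $a(0)=0$.

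The field $B=E-4\sigma\eta\cos\theta$ is analytic and periodic. It changes sign because $\eta$ is large. Averaging the last equation in (5.1) shows that $\sigma\eta\cos\theta$ has mean $E/5$. So $B$ has mean $\beta=E/5>0$, and (1.2) holds.

For every real $k$, the function (2.1) is strictly positive, and it lies in $L^2$ by Lemma 2.3. It is therefore the ground state of $h(k)$. Thus $E_0\equiv E=5\beta$. ∎

## 6. A constant field with an electric potential

The same method shows that Danilov's construction [Da] accounts for all flat bands of a Landau Hamiltonian with a bounded potential depending on one variable.

**Theorem 6.** *Let $\beta>0$ and let $V\in L^\infty(\mathbb R)$ be real. The $n$-th band function of*
$$-\partial_x^2+(-i\partial_y-\beta x)^2+V(x)$$
*is identically $E$ if and only if $V=E-\beta-U_n$, where $u$ is a real solution of (1.4) with the end conditions $U_0=0$ and $U_{n+1}=U_n+2\beta$. For $n=0$ this means $V=E-\beta$.*

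*In particular, the operator is purely absolutely continuous if $V$ is not real analytic, or if $V$ is nonconstant and has a limit at one end.*

*Proof.* In §2.1 and §2.2, replace $E$ by the bounded real function $E-V(x)$ in the differential equations, and reflect $V$ in (2.6). All the arguments remain valid. The equation with $j=0$ in (2.3) now reads $V=E-\beta+2p_1'$. The system (2.4) holds with its first equation replaced by $a'=\beta$.

In Section 4 the new end condition is $v_{n+1}=v_n$, so the last diagonal entry of $\mathsf C$ becomes $1$. The matrix is still positive definite, because
$$\langle\mathsf Cv,v\rangle=v_1^2+\sum_{j<n}(v_{j+1}-v_j)^2 .$$
So all solutions are global and bounded. The relation $a_n'=(U_{n+1}-U_n)/2$ holds with $a_n=\beta x$. Hence §4.2 applies with $U_n=E-\beta-V$ and proves sufficiency.

The imaginary part of (2.5) does not involve $V$. So §4.4 applies, with any $x_0$ and the given $\beta$, and proves necessity.

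Finally, $v_n=-(\mathsf C^{-1}u'')_n$ has mean zero. So if $U_n$ is constant, then $v_n=0$, and (1.4) shows that $u$ is the equilibrium. The first argument of §4.3 then shows that a nonconstant $U_n$ has no limit at either end. ∎
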